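# Counterexamples to Matui's AH conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove Matui's AH conjecture. Every homomorphism from a countable group to a countable free abelian group occurs as the index map $\mathsf F(G)/\mathsf A(G)\to H_1(G)$ of a minimal principal groupoid $G$ on the Cantor set. Thus the AH sequence can fail to be exact at both places. Also, the commutator subgroup of the topological full group of a minimal groupoid need not be simple, which answers a question of Nekrashevych. The conjecture already fails for a free minimal action of the free group of rank two.

## 1. Introduction

Let $G$ be an ample Hausdorff groupoid with compact unit space. Its *topological full group* $\mathsf F(G)$ consists of the compact open bisections with source and range $G^{(0)}$. A compact open bisection $W$ with $s(W)\cap r(W)=\emptyset$ defines a *transposition*: the bisection $W\cup W^{-1}$, extended by units.

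Let $\mathsf S(G)$ be the normal subgroup generated by the transpositions, and let $\mathsf D(G)$ be the commutator subgroup of $\mathsf F(G)$. Nekrashevych's alternating group $\mathsf A(G)\le \mathsf S(G)\cap\mathsf D(G)$ is generated by the analogous 3-cycles. The *index map* $I\colon\mathsf F(G)\to H_1(G)$, $W\mapsto[1_W]$, vanishes on $\mathsf S(G)$.

**AH conjecture** (Matui [M3, Conjecture 2.9]). *If $G$ is minimal, effective and second countable, and $G^{(0)}$ is a Cantor set, then the sequence*
$$H_0(G)\otimes\mathbb Z/2\xrightarrow{\ j\ }\mathsf F(G)_{\rm ab}\xrightarrow{\ I_{\rm ab}\ }H_1(G)\longrightarrow0$$
*is exact.*

Here $j$ sends $[1_{s(W)}]\otimes1$ to the class of the transposition defined by $W$. Put $\mathsf Q(G)=\mathsf F(G)/\mathsf S(G)$. Then $\operatorname{coker}j=\mathsf Q(G)_{\rm ab}$, so the conjecture says that $I$ induces an isomorphism $\mathsf Q(G)_{\rm ab}\to H_1(G)$.

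### Previous results

Matui proved the conjecture for principal almost finite groupoids, shifts of finite type, and products of the latter [M1, M2, M3]. Nyland and Ortega proved it for graph groupoids [NO]. The most general result is due to Li [L], who proved it for all minimal groupoids with comparison, and proved an amplified version for all ample groupoids.

Comparison is now known for Cantor actions of amenable groups (Glasner–Liu [GL]). It is also known for minimal topologically amenable ample groupoids (Elek–Timár [ET] in the principal case, Liu–Ma–Wu [LMW] in general). So the conjecture holds in these cases. Boldrini and Prasad [BP] constructed topologically free minimal actions of $\mathbb F_\infty$ without comparison, so Li's theorem does not cover the whole conjecture.

A related problem concerns simplicity. For minimal effective $G$, the group $\mathsf A(G)$ is simple and lies in every nontrivial normal subgroup of $\mathsf F(G)$ [N]. It equals $\mathsf D(G)$ when $G$ is also almost finite or purely infinite [M2]. Nekrashevych asked for a minimal example with $\mathsf A(G)\neq\mathsf D(G)$ [N, after Theorem 4.1]. The question is recorded as open in [DM].

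### New results

**Theorem A.** *Let $\theta\colon\Gamma\to\Lambda$ be any homomorphism from a countable group to a countable free abelian group. There is a minimal, principal, second countable Hausdorff étale groupoid $G$ on the Cantor set, with an invariant probability measure, such that:*

1. *$H_0(G)\otimes\mathbb Z/2=0$ and $\mathsf S(G)=\mathsf A(G)$;*
2. *there are isomorphisms $\mathsf F(G)/\mathsf A(G)\cong\Gamma$ and $H_1(G)\cong\Lambda$ which identify the index map with $\theta$.*

The AH sequence of this groupoid is $0\to\Gamma_{\rm ab}\to\Lambda\to0$. For $\Gamma=\Lambda=\mathbb Z$ and $\theta=0$, it is exact at neither place. For nonabelian $\Gamma$ we get $\mathsf A(G)\ne\mathsf D(G)$, so $\mathsf D(G)$ is not simple.

The conjecture also fails for actions of finitely generated groups.

**Theorem B.** *In each statement, $G$ denotes the transformation groupoid.*

1. *For every $n\ge2$ there is a free minimal action of $\mathbb F_n$ on the Cantor set such that $\ker I_{\rm ab}/\operatorname{im}j$ has an element of infinite order and $\mathsf Q(G)$ contains a nonabelian free group.*
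2. *For every $n\ge3$ there is a free minimal action of $\mathbb F_n$ on the Cantor set such that $\operatorname{coker}I$ has an element of infinite order.*

*In both cases one can instead take a topologically free minimal subshift.*

By Li's theorem, none of these actions has comparison.

### Method

We start with a system of formal equidecompositions, called a net. A cube complex defined by linear inequalities gives the net a fundamental group and an index map (§2). We find moves that enlarge the net without changing these invariants (§3). Infinitely many moves produce a minimal principal groupoid for which the invariants are exactly $\mathsf Q(G)$ and $I$ (§4). It remains to choose the initial net (§§5–6).

Several ideas have precedents. Our nets are versions of Petri nets, and $\Pi(N)$ below is a groupoid version of the monoidal category of Meseguer–Montanari [MM]. The cube complex is a commutative analogue of the Squier complex [GS]. Repeated free refinement is used by Ara–Exel [AE] and Wehrung [W] to control type semigroups. Lemma 3.1 was suggested by round elimination [B+] and by Marks' games [Ma]. The colouring technique in §6 is in the spirit of [E, Be].

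Besides standard algebraic topology, the proofs use two cited facts.

* **(F1)** If a clopen set $Y\subseteq G^{(0)}$ meets every orbit of an ample Hausdorff groupoid $G$, then the inclusion $G|_Y\to G$ induces isomorphisms in homology ([M1]; [FKPS, Lemma 4.3]). We use this only for second countable $G$.
* **(F2)** For minimal effective $G$ on the Cantor set, $\mathsf S(G)/\mathsf A(G)$ is a quotient of $H_0(G)\otimes\mathbb Z/2$ [N, §7].

## 2. Nets

A *Stone space* will mean a nonempty compact metrizable totally disconnected space. We identify clopen sets with their indicator functions, and $\mathbb N$ includes $0$.

An *additive groupoid* is a groupoid whose objects and arrows are commutative monoids, such that the source, range and identity maps are homomorphisms and the *interchange law*
$$(\alpha+\beta)(\alpha'+\beta')=\alpha\alpha'+\beta\beta'$$
holds whenever the right side is defined. For an arrow $\alpha\colon f\to g$ we then have
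$$\alpha+\alpha^{-1}=(1_g+\alpha^{-1})(\alpha+1_g)=(\alpha^{-1}+1_g)(\alpha+1_g)=1_{f+g}.\tag{2.1}$$

**Definition.** A *net* $N$ consists of a Stone space $V$, a countable set $T$ of *transitions*, and nonzero functions $a_t,b_t\in C(V,\mathbb N)$ for $t\in T$. We write $t\colon a_t\to b_t$, and call these functions the source and range of $t$. The net is *plain* if all $a_t,b_t$ are indicator functions. A *balanced measure* is a finite Borel measure $\mu$ on $V$, of full support, with $\int a_t\,d\mu=\int b_t\,d\mu$ for all $t$.

A transition is only a symbol. No map from $a_t$ to $b_t$ is given.

Let $\Pi(N)$ be the groupoid with object set $C(V,\mathbb N)$, generators
$$(f,t)\colon f+a_t\to f+b_t\qquad(f\in C(V,\mathbb N),\ t\in T),$$
and relations
$$(f+b_t,u)(f+a_u,t)=(f+b_u,t)(f+a_t,u).\tag{2.2}$$
For $t=u$ the relation is trivial.

The presentation is invariant under adding a function $g$, which gives a functor $\alpha\mapsto\alpha+g$. For $\alpha\colon f\to f'$ and $\beta\colon g\to g'$ we have
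$$(\beta+f')(\alpha+g)=(\alpha+g')(\beta+f).$$
Indeed, this is (2.2) for generators, and it passes to inverses and products. Defining $\alpha+\beta$ to be this arrow makes $\Pi(N)$ an additive groupoid.

We abbreviate $(0,t)$ to $t$. The relations (2.2) hold in any additive groupoid. Hence an additive functor on $\Pi(N)$ is specified by a monoid homomorphism on objects and an arbitrary choice of arrows, with the right sources and ranges, as the images of the transitions.

Write $\mathbb Z^{(T)}$ and $\mathbb R^{(T)}$ for the finitely supported vectors. Define $\partial\colon\mathbb Z^{(T)}\to C(V,\mathbb Z)$ by $\partial t=b_t-a_t$. Fix a nonzero *marking* $m\in C(V,\mathbb N)$. Our invariants are
$$\pi(N,m)=\operatorname{Aut}_{\Pi(N)}(m),\qquad Z(N)=\ker\partial,\qquad \iota\colon\pi(N,m)\to Z(N),$$
where $\iota$ counts the signed occurrences of each transition.

### The cube complex

For $\psi\in\mathbb R^{(T)}$ put
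$$h(\psi)=m+\sum_t\big(\lfloor\psi_t\rfloor b_t-\lceil\psi_t\rceil a_t\big)\in C(V,\mathbb Z),\qquad P=P(N,m)=\{\psi:h(\psi)\ge0\}.$$
The function $h$ is constant on the open cubes of the standard cubulation, and does not decrease on passing to a face. So $P$ is a cube complex, which we give the CW topology. The group $Z(N)$ acts freely on $P$ by translations. Put $K=P/Z(N)$.

**Lemma 2.1.** *We have $\pi(N,m)=\pi_1(K,0)$, and $\iota$ is the monodromy of the covering $P\to K$.*

*Proof.* The cube with lowest vertex $\psi$ and set of directions $J\subseteq T$ lies in $P$ exactly when $m+\partial\psi\ge\sum_{t\in J}a_t$. Thus $\psi\mapsto m+\partial\psi$ identifies the vertices of $K$ with the objects of $\Pi(N)$ in $m+\operatorname{im}\partial$. The edges and squares of $K$ correspond to the generators and nontrivial relations at these objects. Both assertions follow. ∎

### Refinements

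A *refinement* $N\to N'$ consists of a continuous surjection $V'\to V$ and, for each $t\in T$, a finite nonempty set of *descendants* in $T'$. These sets must be pairwise disjoint, and
$$a_t=\sum a_{t'},\qquad b_t=\sum b_{t'},$$
where the sums run over the descendants of $t$. Here and below, functions on $V$ are pulled back to $V'$ without change of notation. The net $N'$ may also have *new* transitions, which are not descendants.

Sending $t$ to the sum of its descendants defines maps $\Pi(N)\to\Pi(N')$ and $Z(N)\to Z(N')$, compatible with $\iota$. The refinement is *conservative* if $\pi(N,m)\to\pi(N',m)$ and $Z(N)\to Z(N')$ are isomorphisms.

The same formula defines a linear embedding $\Delta\colon\mathbb R^{(T)}\to\mathbb R^{(T')}$ with $\Delta^{-1}(P')=P$. It sends an edge to a diagonal of a cube, and that diagonal represents the sum of the descendants. So Lemma 2.1 gives the following criterion.

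**Lemma 2.2.** *Suppose that $\Delta Z(N)=Z(N')$, and that $P'$ admits a $Z(N')$-equivariant strong deformation retraction onto $\Delta P$. Then the refinement is conservative.* ∎

## 3. Conservative moves

In each move, the transitions not mentioned are pulled back. All moves preserve plainness. On $V\times\{0,1\}$, let $\chi_i$ be the indicator function of $V\times\{i\}$.

**Lemma 3.1.** *Let $t\colon a\to b$ be a transition, and put $V'=V\times\{0,1\}$. Each of the following replacements of $t$ by two descendants $t_0,t_1$ is conservative.*

* ***Splitting.*** *Given $a=a_0+a_1$ with nonzero $a_i\in C(V,\mathbb N)$, take $t_i\colon a_i\to b\chi_i$.*
* ***Twisting.*** *Take $t_i\colon a\chi_i\to b\chi_{1-i}$.*

*In both cases a balanced measure lifts to a balanced measure.*

*Proof.* Write $\psi_0,\psi_1$ for the coordinates of $t_0,t_1$. If $\partial'\psi=0$, comparing the two sheets gives $(\psi_0-\psi_1)b=0$ for splitting, and $(\psi_0-\psi_1)(a+b)=0$ for twisting. Hence $\psi_0=\psi_1$, and $Z(N')=\Delta Z(N)$.

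Let $\psi_-=\min(\psi_0,\psi_1)$ and $\psi_+=\max(\psi_0,\psi_1)$. Let $g\in C(V,\mathbb Z)$ be the contribution to $h'(\psi)$ of $m$ and the other transitions. Taking the minimum over the two sheets, the condition $\psi\in P'$ becomes
$$g+\lfloor\psi_-\rfloor b-\lceil\psi_0\rceil a_0-\lceil\psi_1\rceil a_1\ge0\qquad\text{(splitting)},$$
$$g+\lfloor\psi_-\rfloor b-\lceil\psi_+\rceil a\ge0\qquad\text{(twisting)}.$$
Both conditions persist when the larger of $\psi_0,\psi_1$ is decreased linearly to the smaller. This is an equivariant strong deformation retraction onto $\Delta P$, so Lemma 2.2 applies.

To lift $\mu$, give sheet $i$ the weight $\int a_i\,d\mu/\int a\,d\mu$ for splitting, and the weight $1/2$ for twisting. ∎

Reversing a transition changes none of the invariants, so we may also split along a decomposition of the range. By iterating, we may split into any finite number of parts.

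A *chain* is a sequence of distinct transitions $t_1,\dots,t_k$ with $b_{t_i}=a_{t_{i+1}}$ for $i<k$. The next move will remove isotropy.

**Lemma 3.2.** *Given a chain $t_1,\dots,t_k$, there is a conservative refinement which replaces each $t_i$ by two descendants $t_{i,0},t_{i,1}$, with the following property. For $\varepsilon=0,1$, the sequence $t_{1,\varepsilon},\dots,t_{k,\varepsilon}$ is a chain, and the source of its first term and the range of its last term have disjoint supports. Balanced measures lift.*

*Proof.* For $k=1$, twist. For $k>1$, first replace $t_k$ by a transition $u\colon a_{t_1}\to b_{t_k}$. The mutually inverse substitutions
$$u=t_k\cdots t_1,\qquad t_k=u(t_{k-1}\cdots t_1)^{-1}$$
identify the groupoids $\Pi$ of the two nets. Their abelianizations identify the groups $Z$. The two nets also have the same balanced measures.

Twist $u$ into $u_0,u_1$. Split $t_1$ along $a_{t_1}=a_{u_0}+a_{u_1}$. Then split $t_2$ along $a_{t_2}=b_{t_{1,0}}+b_{t_{1,1}}$, and continue up to $t_{k-1}$. Finally, use substitutions as above to replace each $u_\varepsilon$ by
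$$t_{k,\varepsilon}=u_\varepsilon(t_{k-1,\varepsilon}\cdots t_{1,\varepsilon})^{-1}.$$

Every step induces isomorphisms on $\pi$ and $Z$. By the interchange law, the composite sends $t_i$ to $t_{i,0}+t_{i,1}$ for every $i$, including $i=k$. So it is the map induced by a refinement. The chain with index $\varepsilon$ runs from $a_{u_\varepsilon}$ to $b_{u_\varepsilon}$, and these have disjoint supports. ∎

The last two moves will give divisibility of $H_0$ and minimality.

**Lemma 3.3.** *Suppose $N$ has a balanced measure $\mu$, and let $U\subseteq V$ be nonempty and clopen. Each of the following can be achieved by a conservative refinement to which $\mu$ lifts.*

1. *Add a transition whose source and range partition $U$.*
2. *Add finitely many transitions whose sources partition the whole space and whose ranges are subsets of $U$.*

*Proof.* (1) On $V\times\{0,1\}$ add the transition $1_U\chi_0\to1_U\chi_1$, with coordinate $\omega$. Comparing the sheets shows that $\omega=0$ on $Z(N')$. The complex $P'$ is defined by $h(\psi)\ge\lceil|\omega|\rceil1_U$. Shrinking $\omega$ linearly to $0$ gives the retraction required by Lemma 2.2.

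(2) Choose an integer $d$ with
$$d\,\mu(U)>\mu(V)+\textstyle\int m\,d\mu.\tag{3.1}$$
Let $V'=V\times\{1,\dots,d\}\times\{0,1\}^d$, with points $(v,l,\beta)$. For $1\le i\le d$ add a transition
$$\{l=i\}\longrightarrow\{v\in U,\ \beta_i=1\},$$
with coordinate $\omega_i$. To lift $\mu$, take $l$ uniform, and take the $\beta_i$ independent and equal to $1$ with probability $\mu(V)/(d\mu(U))\in(0,1)$.

Comparing points over $U$ which differ only in $\beta_i$ shows that $\omega_i=0$ on $Z(N')$. So $Z(N')=\Delta Z(N)$.

Minimizing over $l$ and $\beta$, we find that $P'$ is defined by
$$h(\psi)\ge M(\omega)+M'(\omega)1_U,\tag{3.2}$$
where
$$M(\omega)=\max_i\lceil\omega_i\rceil,\qquad M'(\omega)=\sum_i\max(0,-\lfloor\omega_i\rfloor).$$
Since $\mu$ is balanced, $\int h(\psi)\,d\mu\le\int m\,d\mu$ for every $\psi$. If $M(\omega)=-k\le-1$, then $M'(\omega)\ge dk$. Integrating (3.2) would then give
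$$\textstyle\int m\,d\mu\ge k\big(d\mu(U)-\mu(V)\big),$$
contrary to (3.1). Thus $M(\omega)\ge0$ on $P'$.

Consequently $M(\lambda\omega)\le M(\omega)$ and $M'(\lambda\omega)\le M'(\omega)$ for $0\le\lambda\le1$. So shrinking $\omega$ to $0$ stays in $P'$, and Lemma 2.2 applies. ∎

## 4. From nets to groupoids

### Graphs and their path groupoids

A *graph* $\Xi$ consists of a Stone space $V$ of vertices, an edge space $E$ which is a countable disjoint union of Stone spaces, and local homeomorphisms $s,r\colon E\to V$. Paths may traverse edges in either direction.

Let $G(\Xi)$ be the groupoid of reduced finite paths. It has a basis of compact open *elementary bisections*
$$D_k^{\varepsilon_k}\cdots D_1^{\varepsilon_1}\qquad(\varepsilon_i=\pm1).\tag{4.1}$$
Here the $D_i\subseteq E$ are compact open sets on which $s$ and $r$ are injective, the range of each factor is the source of the next, and all the resulting paths are reduced. For $k=0$ we take clopen subsets of $V$. The groupoid $G(\Xi)$ is ample, Hausdorff and second countable. It is principal exactly when $\Xi$ has no cycles.

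Put
$$Z(\Xi)=\ker\big(r_*-s_*\colon C_c(E,\mathbb Z)\to C(V,\mathbb Z)\big).$$
Counting the signed edges of paths defines a homomorphism $\kappa\colon C_c(G(\Xi),\mathbb Z)\to C_c(E,\mathbb Z)$. It sends the indicator function of (4.1) to $\sum_i\varepsilon_i1_{D_i}$.

**Lemma 4.1.** *The map $\kappa$ induces an isomorphism $H_1(G(\Xi))\cong Z(\Xi)$.*

*Proof.* Recall that $H_1=\ker\delta_1/\operatorname{im}\delta_2$, where $\delta_1=s_*-r_*$. The group $\operatorname{im}\delta_2$ is generated by the elements $1_W+1_{W'}-1_{WW'}$, for compact open bisections with $s(W)=r(W')$. The map $\kappa$ kills these elements. Modulo them, the indicator function of (4.1) equals its image under $\kappa$.

Hence $\kappa$ identifies $C_c(G(\Xi),\mathbb Z)/\operatorname{im}\delta_2$ with $C_c(E,\mathbb Z)$, and $\delta_1$ becomes $s_*-r_*$. ∎

Next we assemble the groups $\mathsf Q$ into an additive groupoid. Let $\widetilde G$ be the product of $G(\Xi)$ with the full equivalence relation on $\mathbb N$. For compact open $Y\subseteq V\times\mathbb N$, let $|Y|\in C(V,\mathbb N)$ count the points in its fibres.

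Call a bisection of $\widetilde G$ *vertical* if all its $G(\Xi)$-components are units. If $|Y|=|Y'|$, there is a vertical bisection from $Y$ to $Y'$. A vertical bisection from $Y$ to itself is a locally constant permutation of the fibres, so it is a product of transpositions.

Consider the groupoid whose objects are the sets $Y$ and whose arrows are the compact open bisections of $\widetilde G$. The family of subgroups $\mathsf S(\widetilde G|_Y)$ is invariant under conjugation, so we may divide by it. In the quotient there is exactly one vertical arrow $Y\to Y'$ whenever $|Y|=|Y'|$. Identify objects along these arrows.

The result is a groupoid $\mathcal B(\Xi)$ with object set $C(V,\mathbb N)$. It is additive: to add two arrows, choose representatives with disjoint sources and disjoint ranges, and take their union. By construction,
$$\operatorname{Aut}_{\mathcal B(\Xi)}(m)=\mathsf Q(G_m),\qquad\text{where }G_m=\widetilde G|_Y\text{ and }|Y|=m.$$

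Edge counting, ignoring the $\mathbb N$-coordinates, defines $\kappa\colon\mathsf Q(G_m)\to Z(\Xi)$. If the support of $m$ meets every orbit, then (F1) and Lemma 4.1 identify $H_1(G_m)$ with $Z(\Xi)$, and identify the index map with $\kappa$.

### Realizations

A *realization* of a net $N$ consists of a graph $\Xi$, a continuous map from its vertex space to the space of $N$, and pairwise disjoint compact open sets $E_t\subseteq E$ satisfying
$$s_*1_{E_t}=a_t,\qquad r_*1_{E_t}=b_t.$$
It is *tight* if the sets $E_t$ cover $E$.

Partitioning $E_t$ into bisections and adding their classes gives an arrow $a_t\to b_t$ of $\mathcal B(\Xi)$, independent of the partition. These arrows define an additive functor $\Phi\colon\Pi(N)\to\mathcal B(\Xi)$. Together with $t\mapsto1_{E_t}$, this gives a commutative square
$$\begin{array}{ccc}\pi(N,m)&\xrightarrow{\ \Phi\ }&\mathsf Q(G_m)\\ {\scriptstyle\iota}\downarrow&&\downarrow{\scriptstyle\kappa}\\ Z(N)&\longrightarrow&Z(\Xi).\end{array}$$
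Call the realization *exact* if both horizontal maps are isomorphisms.

**Theorem 4.2.** *Let $(N,m)$ be a marked net which is plain or has finitely many transitions.*

1. *It has a tight exact realization without cycles.*
2. *If $N$ has a balanced measure, then it has an exact realization $\Xi$ without cycles, on a Cantor set, such that $G(\Xi)$ is minimal, has an invariant probability measure, and has $2$-divisible $H_0$.*

*Proof.* A net with finitely many transitions can be made plain by finitely many splittings: first split the sources into indicator functions, and then the ranges. So assume that $N$ is plain. We construct conservative refinements $N=N_0\to N_1\to\cdots$ using §3.

Each stage will create countably many *tasks*. Each task can be carried out at any later stage by finitely many moves, and then remains accomplished. A diagonal enumeration therefore accomplishes all of them.

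**Step 1: the limit graph.** For every transition $t$ and clopen set $U$ at a given stage, impose this task:

> Each descendant of $t$ has its source inside $U$ or disjoint from $U$, and likewise its range.

It is accomplished by splitting the current descendants of $t$.

Let $V_\infty=\varprojlim V_i$, and regard all sources and ranges as subsets of $V_\infty$. For $x\in a_t$, there is at each later stage exactly one descendant of $t$ whose source contains $x$. The ranges of these descendants are nested nonempty compact sets. By the tasks, their intersection is a single point $\rho_t(x)$.

The symmetric construction gives an inverse to $\rho_t$. The map $\rho_t$ sends the source of each descendant onto its range, so by the tasks it is a homeomorphism $a_t\to b_t$.

For each transition $t$ which belongs to $N_0$ or is new at some stage, let $E_t$ be a copy of $a_t$, with $s$ the inclusion and $r=\rho_t$. Let $E$ be the disjoint union of these sets. For a descendant $t'$ of $t$, let $E_{t'}\subseteq E_t$ be the copy of $a_{t'}$.

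The resulting graph $\Xi$ realizes every $N_i$. Moreover:

$(*)$ *Every compact open subset of $E$ is, for all large $i$, a finite disjoint union of sets $E_t$ with $t\in T_i$.*

**Step 2: removing cycles.** For every sequence $t_1,\dots,t_k$ of distinct transitions at a given stage, each possibly reversed, impose this task:

> However the construction continues, $\Xi$ has no closed path $e_1,\dots,e_k$ with $e_i\in E_{t_i}$.

To accomplish it, we first use splittings to produce, for $l=1,\dots,k$ in turn, a finite family of chains $(u_1,\dots,u_l)$ such that:

* each $u_i$ is a current descendant of $t_i$;
* no two chains share a transition;
* every path $e_1,\dots,e_l$ with $e_i\in E_{t_i}$ follows one of the chains, meaning that $e_i\in E_{u_i}$ for all $i$.

For $l=1$, take the descendants of $t_1$. Suppose we have such chains of length $l<k$. Their terminal sets $C=b_{u_l}$ are pairwise disjoint. So are the sources $a_u$ of the current descendants $u$ of $t_{l+1}$.

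Partition each $C$, and each $a_u$, into the nonempty intersections $C\cap a_u$ and a possible remainder. Split each $u$ according to the partition of its source. Split each chain into parallel chains according to the partition of its terminal set, working backwards from its last transition. These splittings do not interfere, since they concern distinct transitions. Joining the two pieces which meet in each $C\cap a_u$ gives the required chains of length $l+1$.

Now apply Lemma 3.2 to each of the chains of length $k$. Every path in question then follows a chain whose initial and terminal sets are disjoint, so it is not closed.

The edges of a cycle are distinct. By $(*)$, they would belong to distinct transitions at some stage. Hence these tasks ensure that $\Xi$ has no cycles.

**Step 3: the additional properties.** For (1), impose no further tasks. No new transitions are added, so the realization is tight.

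For (2), lift the balanced measure at every move, and apply both parts of Lemma 3.3 to every nonempty clopen set $U$ of every stage. The first part shows that $V_\infty$ has no isolated points and that each generator $[1_U]$ of $H_0$ is divisible by $2$. The second shows that every orbit meets every $U$. The limit measure is invariant by $(*)$, and we normalize it.

**Step 4: exactness.** By $(*)$ we have $C_c(E,\mathbb Z)=\varinjlim\mathbb Z^{(T_i)}$. Therefore
$$Z(\Xi)=\varinjlim Z(N_i)=Z(N).$$

Let $\Pi_\infty=\varinjlim\Pi(N_i)$. Its object set is $C(V_\infty,\mathbb N)$, and its automorphism group at $m$ is $\varinjlim\pi(N_i,m)=\pi(N,m)$. It suffices to show that the induced functor $\Phi\colon\Pi_\infty\to\mathcal B(\Xi)$ is an isomorphism. We construct its inverse.

For compact open $D\subseteq E$, let $[D]$ be the sum in $\Pi_\infty$ of the transitions which make up $D$ as in $(*)$. This does not depend on the stage, and it is additive in $D$.

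Partition a compact open bisection $W$ of $\widetilde G$ into pieces $D_k^{\varepsilon_k}\cdots D_1^{\varepsilon_1}\times\{(p,q)\}$, with first factor elementary. Define
$$\Psi(W)=\sum_{\text{pieces}}[D_k]^{\varepsilon_k}\cdots[D_1]^{\varepsilon_1},$$
where a piece with $k=0$ contributes an identity arrow. Subdividing a piece does not change this sum, by the interchange law. Any two partitions have a common refinement, and the sets $D_i$ are determined by the reduced paths in a piece. So $\Psi$ is well defined and additive.

Suppose $s(W)=r(W')$. Partition both bisections so that their pieces match and the amount of cancellation is constant on each product of pieces. Each cancellation removes a pair $[D]^{\pm1}[D]^{\mp1}$. The interchange law then gives $\Psi(WW')=\Psi(W)\Psi(W')$.

The functor $\Psi$ sends vertical bisections to identities. By (2.1), it also sends transpositions to identities. Thus it descends to $\mathcal B(\Xi)$. Finally, $\Psi\Phi$ fixes every transition, and $\Phi\Psi$ fixes the class of every piece above. Both composites are additive and fix all objects, so both are identity functors. ∎

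## 5. Proof of Theorem A

**Proposition 5.1.** *For $\theta\colon\Gamma\to\Lambda$ as in Theorem A, there is a plain marked net with a balanced measure whose map $\iota$ is isomorphic to $\theta$.*

*Proof.* Choose a connected, locally finite simplicial complex $L$ of dimension at most $2$ with $\pi_1(L,v_0)=\Gamma$. For example, exhaust a triangulated presentation complex by finite subcomplexes, and take the 2-skeleton of a triangulated mapping telescope.

Let $J$ be a basis of $\Lambda$, and let $\mathbb T=\bigoplus_J\mathbb R/5\mathbb Z$ with its CW topology. This is a $K(\Lambda,1)$. Choose a based map $\varphi=(\varphi_i)_{i\in J}\colon L\to\mathbb T$ inducing $\theta$.

Each finite subcomplex of $L$ maps into a finite subtorus. So $L$ is covered by open sets on which all the $\varphi_i$ have images of diameter less than $1$. After subdividing, we may assume that every closed vertex star $\operatorname{St}(v)$ lies in such a set. After a further barycentric subdivision, $L$ is also a flag complex.

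Let $B_{v,i}$ be the union of the closed edges $[k,k+1]$ of $\mathbb R/5\mathbb Z$ which meet $\varphi_i(\operatorname{St}(v))$. It is an arc of length $1$ or $2$.

*The net.* Let $T=L^{(0)}\sqcup(J\times\mathbb Z/5)$. Define affine functions on $\mathbb R^{(T)}$ by
$$x_v=\delta_{v,v_0}+\psi_v,\qquad z_{i,k}=\delta_{k,0}+\psi_{i,k-1}-\psi_{i,k}.$$
Consider the following inequalities, all of which hold at $\psi=0$:

* (a) $0\le x_v\le1$ for all $v$; $\ 0\le\sum_vx_v-1\le2$; and $0\le x_v+x_w\le1$ for distinct nonadjacent $v,w$.
* (b) $0\le z_{i,k}\le1$ for all $i,k$.
* (c) $0\le x_v+z_{i,k}\le1$ whenever $k\notin B_{v,i}$.

Each inequality $0\le\ell\le c$ gives two affine functions, $\ell$ and $c-\ell$. Recording its constant term and its coefficients makes each of these a point of $\{0,1,2\}\times\{-1,0,1\}^T$. Let $V$ be the closure of this countable set of points.

Let $m$ be the constant term. Let $a_t$ and $b_t$ be the sets where the coefficient of $\psi_t$ is $-1$ and $+1$ respectively; these are nonempty. Give $\ell$ and $c-\ell$ equal positive masses, summable over all the inequalities. This defines a balanced measure.

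*Its cube complex.* The value of $h(\psi)$ at an affine function is the minimum of that function on the smallest closed cube containing $\psi$. So $P$ is the union of the closed cubes on which (a)–(c) hold.

The group $Z(N)$ is the common kernel of the linear parts. It consists of the integer vectors with all $\psi_v=0$ and with $\psi_{i,k}$ independent of $k$. Thus $Z(N)=\Lambda$.

In the $x$-coordinates, the cubes satisfying (a) make up the set of nonnegative vectors whose largest entry is $1$ and whose support is a simplex of $L$. Here we use that $L$ is flag and has dimension at most $2$. Radial projection identifies this set with $L$.

For fixed $i$, an integer point satisfying (b) has exactly one $z_{i,k}$ equal to $1$. Increasing $\psi_{i,k}$ by one moves this $1$ to position $k+1$. No square satisfies (b), since its lowest vertex would need two nonzero $z_{i,k}$. So the cubes satisfying (b) form a line, whose quotient by $\mathbb Z(1,1,1,1,1)$ is the circle $\mathbb R/5\mathbb Z$.

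Imposing (c) now gives
$$K=\{(x,\zeta)\in L\times\mathbb T:\ \zeta_i\in B_{v,i}\text{ for all }i\in J\text{ and }v\in\operatorname{supp}x\}.$$
This contains the graph of $\varphi$. The shortest arc between two points of $B_{v,i}$ is unique and lies in $B_{v,i}$. Moving each $\zeta_i$ along the shortest arc to $\varphi_i(x)$ therefore deformation retracts $K$ onto the graph of $\varphi$. The homotopy is continuous because only finitely many coordinates move on each cell.

Thus $\pi_1(K)=\Gamma$. The covering $P\to K$ is pulled back from the universal covering of $\mathbb T$, so its monodromy is $\varphi_*=\theta$. Lemma 2.1 completes the proof. ∎

*Proof of Theorem A.* Apply Theorem 4.2(2) to this net, and put $G=G_m$. This groupoid is minimal, principal, Hausdorff and second countable. Its unit space is a Cantor set, and it has an invariant probability measure.

Exactness of the realization identifies $I\colon\mathsf Q(G)\to H_1(G)$ with $\theta$. By (F1), $H_0(G)$ is $2$-divisible. By (F2), $\mathsf S(G)=\mathsf A(G)$. ∎

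## 6. Proof of Theorem B

Lemma 3.3 adds generators, so here we obtain minimality in a different way.

Fix $n\ge2$. Let $N$ be a net on the two-point space $\{y,z\}$ with transitions
$$\alpha_1,\dots,\alpha_n\colon y\to y,\qquad \tau_l\colon n_l\,z\to k_l\,y\quad(1\le l\le q),\tag{6.1}$$
where $n_l,k_l\ge1$ and $\sum_l n_l=n$. Take the marking $m=y+z=1$, so that $G_m=G(\Xi)$ for every realization.

Call a tight realization an *$N$-graph*. Its vertices are labelled $y$ or $z$, and its edges are labelled by transitions. The label of a vertex determines its numbers of incoming and outgoing edges of each label. The label of an edge determines the labels of its ends.

Hence every component of every $N$-graph has the same labelled universal cover $\mathcal T$. This is an infinite tree of bounded degree. Its label-preserving automorphism group $\operatorname{Aut}\mathcal T$ is transitive on the vertices of each label.

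For an $N$-graph $\Xi$, the map $Z(N)\to Z(\Xi)=H_1(G(\Xi))$ is injective. Call $\Xi$ *faithful* if:

* $\Phi\colon\pi(N,m)\to\mathsf Q(G(\Xi))$ is injective, and so is the induced map on abelianizations;
* an element of $Z(N)$ lies in the image of the index map only if it lies in the image of $\iota$.

**Proposition 6.1.** *There is a faithful $N$-graph whose groupoid is the transformation groupoid of a free minimal Cantor action of $\mathbb F_n$. There is also one for which the action is a topologically free minimal subshift.*

*Proof.* A *covering* $\Xi'\to\Xi$ will mean a continuous label-preserving map of $N$-graphs which is bijective on the incoming edges, and on the outgoing edges, at each vertex. It need not be surjective.

By path lifting, taking preimages of bisections gives a homomorphism $\mathsf Q(G(\Xi))\to\mathsf Q(G(\Xi'))$. It is compatible with $\Phi$ and with edge counts. So if $\Xi'$ is faithful, then $\Xi$ is faithful.

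The inverse limit of a sequence of coverings of faithful $N$-graphs is also faithful. Indeed, a failure of faithfulness is witnessed by finitely many compact open bisections and finitely many identities among them, their sources and ranges, and their edge counts. Compact open sets come from a finite stage. By compactness, an identity which holds in the limit holds at some finite stage.

**Step 1: spaces of colourings.** For $R\ge2$, let $\nu(R)$ be the largest size of a ball of radius $R$ in $\mathcal T$. An *$R$-colouring* assigns colours in $\{1,\dots,\nu(R)\}$ to the vertices, so that distinct vertices at distance at most $R$ have different colours. Every partial $R$-colouring extends greedily.

Let $C(R)$ be the graph whose vertices are the pairs $(c,v)$ modulo $\operatorname{Aut}\mathcal T$, where $c$ is an $R$-colouring and $v$ is a vertex of $\mathcal T$. Its edges are defined in the same way from pairs $(c,e)$. The topology is generated by the *$r$-cylinders*: the nonempty sets specified by the isomorphism type of the coloured ball of radius $r$.

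Since $R\geq2$, the neighbours of a vertex have distinct colours. So an automorphism which preserves a colouring and fixes a vertex is trivial, and $C(R)$ is an $N$-graph. It has no nontrivial reduced closed path of length at most $R$.

By Theorem 4.2(1), there is a faithful $N$-graph $\Omega$ without cycles. By compactness, its vertex space has a finite clopen partition in which distinct points of the same part have graph distance greater than $R$. Colouring the parts greedily in turn gives a continuous $R$-colouring of $\Omega$, and hence a covering $\Omega\to C(R)$. Therefore every $C(R)$ is faithful.

**Step 2: inserting patterns.** *Given $R$ and $r$, for all large $R'$ there is a covering $C(R')\to C(R)$ such that the orbit of every image point meets every $r$-cylinder.*

Fix an $R$-colouring of a ball $B=B(o,\rho)$ containing a copy of every $R$-coloured ball of radius $r$. To obtain one, place these finitely many patterns far apart and extend greedily. Let $R'\ge2\rho+R$. Given an $R'$-colouring $c'$, proceed as follows.

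1. Go through the colours of $c'$ in increasing order. Select each vertex having the label of $o$, unless an already selected vertex lies within distance $R'$.
2. For each selected $v$, copy the colouring of $B$ to $B(v,\rho)$. Use the isomorphism $B\to B(v,\rho)$ for which the pullback of $c'$ is lexicographically least, for a fixed ordering of $B$. This isomorphism is unique because $c'$ is injective on $B(v,\rho)$.
3. Go through the colours of $c'$ again. Give each uncoloured vertex the least colour not yet used within distance $R$.

At least one vertex is selected, and the selected balls are more than $R$ apart. The result is therefore an $R$-colouring containing every pattern. The rule commutes with $\operatorname{Aut}\mathcal T$, and its value at a vertex depends only on a ball of bounded radius. So it defines the required covering.

**Step 3: the minimal limit.** Use Step 2, with parameters $r_i$, to build coverings
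$$C(R_1)\leftarrow C(R_2)\leftarrow\cdots,\qquad R_i\to\infty.$$
Choose $r_i$ so large that, for all $k\le i$, the preimage in $C(R_i)$ of every $i$-cylinder of $C(R_k)$ is a union of $r_i$-cylinders.

The inverse limit $X$ is faithful and has no cycles. Every orbit of $X$ projects onto an orbit of $C(R_i)$ which meets all $r_i$-cylinders. So $X$ is minimal. Its orbits are infinite, so its vertex space is a Cantor set.

**Step 4: the action.** Fix an $R_1$-colouring of $\mathcal T$. Each $z$-vertex $w$ has exactly $n$ neighbours. List them by increasing colour as $p_1(w),\dots,p_n(w)$.

For a $y$-vertex $v$, list the possibly empty set $p_i^{-1}(v)$ by increasing colour as $w_1,\dots,w_d$. Write $\alpha_iv$ for the end of the $\alpha_i$-edge leaving $v$. Define a permutation $g_i$ of the vertices by
$$v\mapsto w_1\mapsto\cdots\mapsto w_d\mapsto\alpha_iv.\tag{6.2}$$

The edges joining $v$ to $w_1,\dots,w_d,\alpha_iv$ form a star. As $(v,i)$ varies, these stars partition the edges of $\mathcal T$. The Schreier graph of $g_1,\dots,g_n$ is obtained by replacing each star by the path (6.2) on the same vertices, so it is again a tree. Thus the $g_i$ define a free transitive action of $\mathbb F_n$ on the vertices of $\mathcal T$.

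The rules for $g_i^{\pm1}$ are local and commute with $\operatorname{Aut}\mathcal T$. So they define full bisections for every $N$-graph $\Xi$ with a covering to $C(R_1)$. By free transitivity on $\mathcal T$, they identify $G(\Xi)$ with a transformation groupoid of $\mathbb F_n$. For $\Xi=X$, the action is free and minimal.

**Step 5: the subshift.** The image $X_1$ of $X$ in $C(R_1)$ is faithful and minimal. It is a subshift: the $1$-cylinders containing the points $gx$, for $g\in\mathbb F_n$, determine the paths (6.2) together with all labels and colours, and hence determine $x$. We show that $X_1$ is topologically free if the $r_i$ are chosen large enough.

Let $g\ne1$, and let $O\subseteq C(R_i)$ be nonempty and clopen. We claim that some point of $O$ has an image in $C(R_1)$ which is not fixed by $g$. Write $c\mapsto\bar c$ for the composite local rule from $R_i$-colourings to $R_1$-colourings.

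Fix $c$ on a ball about the root $o$. Take the ball large enough to force membership in $O$, and to determine the vertex $go\neq o$ and the colours $\bar c$ near $o$ and $go$. If the image point is fixed by $g$, then an automorphism of $(\mathcal T,\bar c)$ carries $o$ to $go$. This automorphism fixes no vertex. So it carries a specified $y$-vertex $u$ to a specified $y$-vertex $u'\neq u$: use $o,go$, or $p_1(o),p_1(go)$, according to the label of $o$.

For $l=1$ or $l=2$, the $\alpha_l$-lines through $u$ and $u'$ are disjoint. For large $k$, the vertices $\alpha_l^ku$ and $\alpha_l^ku'$ are then far from each other and from the fixed ball. The local rule takes at least two values on $y$-vertices, since adjacent vertices receive different colours. We can therefore prescribe $c$ near these two vertices so that their $\bar c$-colours differ, and extend greedily. This excludes the automorphism and proves the claim.

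Not being fixed is an open condition. When choosing $r_i$, consider all $g\neq1$ of length at most $i$, and all nonempty preimages $O$ of $i$-cylinders of $C(R_1)$. Require that, for each such pair, $O$ contain an $r_i$-cylinder whose image has no point fixed by $g$. The image of $X$ meets every $r_i$-cylinder, so the action on $X_1$ is topologically free. In particular $X_1$ is infinite, and hence a Cantor set. ∎

It remains to choose the nets (6.1).

*Proof of Theorem B(1).* Take
$$\tau_1\colon z\to y,\qquad\tau_2,\dots,\tau_n\colon z\to2y.$$
The generators $(0,\alpha_i)$ of $\Pi(N)$ occur in none of the relations (2.2). So there is a functor $\eta\colon\Pi(N)\to\mathbb F_n$ which sends $(0,\alpha_i)$ to the $i$-th free generator and every other generator to $1$.

Let $p$ be the arrow
$$y+z\xrightarrow{\ (y,\tau_1)\ }2y\xrightarrow{\ (0,\tau_2)^{-1}\ }z\xrightarrow{\ (0,\tau_1)\ }y.$$
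The elements $\gamma_i=p^{-1}(0,\alpha_i)p$ of $\pi(N,m)$ map under $\eta$ to the free generators. So they generate a free group of rank $n$.

The element $\gamma=\gamma_1\,(z,\alpha_1)^{-1}$ satisfies $\iota(\gamma)=\alpha_1-\alpha_1=0$. But $\eta(\gamma)$ is a free generator, so $\gamma$ has infinite order in $\pi(N,m)_{\rm ab}$.

Apply Proposition 6.1. By faithfulness, $\mathsf Q(G)$ contains $\mathbb F_n$. Moreover, $\Phi(\gamma)$ has index zero and has infinite order in $\mathsf Q(G)_{\rm ab}=\mathsf F(G)_{\rm ab}/\operatorname{im}j$. ∎

*Proof of Theorem B(2).* Take
$$\tau_1\colon z\to2y,\qquad\tau_2\colon(n-1)z\to(2n-2)y.$$
Give $y$ weight $1$ and $z$ weight $2$. All transitions preserve total weight. The marking has weight $3$, while each side of $\tau_2$ has weight $2n-2\ge4$. So $\tau_2$ occurs in no word representing an arrow out of $m$.

On the other hand, $(n-1)\tau_1-\tau_2$ belongs to $Z(N)$. No nonzero multiple of it lies in the image of $\iota$. By Proposition 6.1, it gives an element of infinite order in $\operatorname{coker}I$. ∎

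## References

[AE] P. Ara, R. Exel, *Dynamical systems associated to separated graphs, graph algebras, and paradoxical decompositions*, Adv. Math. 252 (2014).

[Be] A. Bernshteyn, *Probabilistic constructions in continuous combinatorics and a bridge to distributed algorithms*, Adv. Math. 415 (2023).

[BP] P. Boldrini, A. Prasad, *Topologically free minimal actions without dynamical comparison*, arXiv:2607.01896.

[B+] S. Brandt et al., *A lower bound for the distributed Lovász local lemma*, Proc. STOC 2016.

[DM] A. Dudko, C. Medynets, *Characters and II₁-factor representations of full groups of Cantor minimal systems*, arXiv:2602.16885.

[E] G. Elek, *Free minimal actions of countable groups with invariant probability measures*, Ergodic Theory Dynam. Systems 41 (2021).

[ET] G. Elek, Á. Timár, *The almost finite–purely infinite dichotomy for minimal amenable ample groupoids*, arXiv:2610.06713.

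[FKPS] C. Farsi, A. Kumjian, D. Pask, A. Sims, *Ample groupoids: equivalence, homology, and Matui's HK conjecture*, Münster J. Math. 12 (2019).

[GL] E. Glasner, C. Liu, *Comparison and almost finiteness for actions of amenable groups*, arXiv:2609.23702.

[GS] V. Guba, M. Sapir, *Diagram groups*, Mem. Amer. Math. Soc. 130 (1997).

[L] X. Li, *Ample groupoids, topological full groups, algebraic K-theory spectra and infinite loop spaces*, Forum Math. Pi 13 (2025); arXiv:2209.08087.

[LMW] C. Liu, X. Ma, J. Wu, *Groupoid strict comparison for ample groupoids: fiberwise supramenability and topological amenability*, arXiv:2610.08511.

[Ma] A. Marks, *A determinacy approach to Borel combinatorics*, J. Amer. Math. Soc. 29 (2016).

[M1] H. Matui, *Homology and topological full groups of étale groupoids on totally disconnected spaces*, Proc. Lond. Math. Soc. 104 (2012).

[M2] H. Matui, *Topological full groups of one-sided shifts of finite type*, J. Reine Angew. Math. 705 (2015).

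[M3] H. Matui, *Étale groupoids arising from products of shifts of finite type*, Adv. Math. 303 (2016).

[MM] J. Meseguer, U. Montanari, *Petri nets are monoids*, Inform. and Comput. 88 (1990).

[N] V. Nekrashevych, *Simple groups of dynamical origin*, Ergodic Theory Dynam. Systems 39 (2019); arXiv:1511.08241.

[NO] P. Nyland, E. Ortega, *Matui's AH conjecture for graph groupoids*, Doc. Math. 26 (2021); arXiv:2003.14055.

[W] F. Wehrung, *Refinement monoids, equidecomposability types, and Boolean inverse semigroups*, Lecture Notes in Math. 2188, Springer, 2017.
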